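\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\MRG}{\mathcal{MRG}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\RSC}{\mathrm{RSC}}
\newcommand{\Kon}{\bar\eta_{\mathrm{Kon}}}
\newcommand{\vg}{\vec{\gamma}}
\newcommand{\va}{\vec{\alpha}}
\newcommand{\vb}{\vec{\beta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title[Complementary subsurfaces in short intervals]{The shapes of complementary subsurfaces to simple closed multi-geodesics of nearly equal length}
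\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arana-Herrera and Calderon proved that, on a closed hyperbolic surface, the rescaled complements of the simple closed multi-geodesics of length at most $L$ equidistribute to the Kontsevich measure. We show that the multi-geodesics with length in $(L-H,L]$ already do so, with relative error $O(H^{-\kappa})$ for all $1\le H\le L$. This gives a power saving in their theorem, and equidistribution in intervals whose width grows arbitrarily slowly. On almost every surface the width may shrink like a power of $L$. On a dense set of surfaces the formula fails for a width that is a negative power of $\log L$.
\end{abstract}

\maketitle
\thispagestyle{empty}
\tableofcontents

\section{Introduction}

Mirzakhani \cite{Mir08b} proved that a closed hyperbolic surface $X$ of genus $g\ge2$ carries asymptotically a constant times $L^{6g-6}$ simple closed multi-geodesics of a given topological type and length at most $L$. Arana-Herrera and Calderon \cite{AHC22} determined what the complements of these multi-geodesics look like. The spine of a complement is a metric ribbon graph, and the rescaled spines equidistribute to the Kontsevich measure. Their proof rests on the ergodicity of the earthquake flow. It gives no rate, and it averages over all lengths up to $L$.

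In this paper we give a rate and remove nearly all of the averaging: it is enough to use lengths in an interval whose width tends to infinity, however slowly. See Theorem \ref{theo:main}.

The statistics of the lengths of individual components were found in \cite{Liu19,Ara20,ES24}, and the analogue of \cite{AHC22} for Jenkins--Strebel differentials in \cite{AHC23}. These results also concern all lengths up to $L$. The closest effective result is the power saving in Mirzakhani's count due to Eskin, Mirzakhani, and Mohammadi \cite{EMM22}; see \cite{Ara24} for filling curves and \cite{Ris26} for the modular punctured torus. The theorem of \cite{EMM22} does not see shapes, and it reaches intervals of width $L^{1-\kappa}$ for a small $\kappa>0$. To our knowledge, Theorem \ref{theo:main} is new in shorter intervals even as a count of geodesics.

Short intervals are also suggested by homogeneous dynamics. The model for \cite{AHC22} is the work of Aka, Einsiedler, and Shapira \cite{AES16} on the lattices orthogonal to integer vectors, and there the vectors range over a sphere rather than a ball.

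\subsection*{Statement of the main theorem.}
We state the results here for non-separating curves. They are proved for every multi-curve, jointly with the position of the multi-curve in $\PML_g$; see Theorems \ref{theo:general}, \ref{theo:ae2}, and \ref{theo:sharp2}.

Put $h:=6g-6$. Let $\mathcal A_X(L,H)$ be the set of oriented, non-separating, simple closed geodesics on $X$ with length in $(L-H,L]$. By \cite{Mir08b}, $\#\mathcal A_X(L,L)\sim n(X)L^h$ with $n(X)>0$. For such a geodesic $\alpha$, cut $X$ along $\alpha$, take the spine, and rescale it so that both boundary components have length one. This gives a point $\RSC_\alpha(X)$ of the moduli space $\MRG_{g-1,2}(1,1)$ of metric ribbon graphs. Let $\Kon$ be the Kontsevich measure on this space, normalized to have mass one. For a function $f$ on it, let $\|f\|$ be the sum of $\sup|f|$ and the largest Lipschitz constant of $f$, in edge length coordinates, on a top-dimensional facet.

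\begin{theorem}\label{theo:main}
There is $\kappa=\kappa(g)>0$ such that for every closed hyperbolic surface $X$ of genus $g$, every $f$ with $\|f\|<\infty$, and all $1\le H\le L$,
\[
\sum_{\alpha\in\mathcal A_X(L,H)}f(\RSC_\alpha(X))
=n(X)\big(L^h-(L-H)^h\big)\Big(\int f\,d\Kon+O_X\big(\|f\|H^{-\kappa}\big)\Big).
\]
\end{theorem}

The case $H=L$ is \cite[Theorem 1.1]{AHC22} with a power saving. At the other extreme, given a non-empty open set of shapes, there is a fixed $H$ such that for all large $L$ the set $\mathcal A_X(L,H)$ contains on the order of $L^{h-1}$ geodesics with shape in that open set.

One would like to dispense with the condition $H\to\infty$ altogether. We can do so for almost every surface.

\begin{theorem}\label{theo:ae}
There is $\kappa=\kappa(g)>0$ such that, given $f$ with $\|f\|<\infty$, for Weil--Petersson almost every $X$ the formula of Theorem \ref{theo:main} holds for all $L\geq 1$ and $L^{-\kappa}\le H\le L$, with the error term replaced by $O_{X,f}(L^{-\kappa})$.
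\end{theorem}

For arbitrary $X$, the range in Theorem \ref{theo:main} is optimal up to a power of $\log L$.

\begin{theorem}\label{theo:sharp}
For a dense set of surfaces $X$, and with $H=(\log L)^{-2h-1}$,
\[
\limsup_{L\to\infty}\frac{\#\mathcal A_X(L,H)}{HL^{h-1}}=\infty.
\]
\end{theorem}

We do not decide whether equidistribution holds for fixed $H$ on \emph{every} surface, and we do not determine the best value of $\kappa$.

\subsection*{Main ideas of the proof.}
We split train tracks until their branches have length about $T=L^{5/24}$. This cuts $\ML_g$ into about $T^h$ cones. On most cones, hyperbolic length is linear up to an exponentially small error; the flatness of the length function goes back to McShane and Rivin \cite{MR95}. Up to the mapping class group there are only finitely many tracks. So a geodesic is encoded by a pair $(y,\beta)$, where $y\in\RR^h$ records the branch lengths of its cone and $\beta\in\ZZ^h$ its weights, and its length is essentially $\langle y,\beta\rangle$.

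We then expand the condition $\langle y,\beta\rangle\in(L-H,L]$ in a Fourier integral. Low frequencies are handled by exponential mixing of the Teichm\"uller flow \cite{AGY06,AR12} and Margulis's thickening \cite{Mar04}, in the spirit of \cite{EMM22}. The spectral gap is far too weak for the other frequencies. For those we apply the Cauchy--Schwarz inequality in $\beta$, which removes both the topological type and the shape from the problem. What remains is to show that few planes spanned by two of the vectors $y$ pass near a short integer vector. We deduce this from a non-concentration estimate for the vectors $y$, which holds because splitting matrices are symplectic.

The use of a factorization of an orbit to produce a bilinear form follows Bourgain and Kontorovich \cite{BK14}, and the Cauchy--Schwarz step is akin to the double large sieve \cite{BI86}. Counting rich lines through their close pairs of points is an idea from incidence geometry; compare \cite{SV04}.

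\subsection*{Organization of the paper.}
In \S\ref{sec:tracks} we construct the cones. In \S\ref{sec:hyp} we linearize lengths and spines and prove non-concentration. In \S\ref{sec:bilinear} we prove the bilinear estimate, and in \S\ref{sec:chart} we count in a single chart. In \S\ref{sec:general} we prove the general form of Theorem \ref{theo:main}, and in \S\ref{sec:short} those of Theorems \ref{theo:ae} and \ref{theo:sharp}.

\section{Train tracks and flat surfaces}\label{sec:tracks}

\subsection*{Outline of this section.}
We fix notation, recall how a train track with lengths and weights defines a flat surface, and show that most of $\ML_g$ is covered by tracks whose branches have comparable lengths.

\subsection*{Notation.}
Put $s:=h/2\ge3$ and $m:=12g-12$. Fix an ordered, oriented, simple closed multi-curve $\vg$ on the closed surface $S_g$, and a point $X$ of Teichm\"uller space $\T_g$. Constants $c,C>0$ and implied constants may depend on $\vg$ and $X$; until \S\ref{sec:short} they are uniform for $X$ in compact sets. Exponents called $N$ depend only on $g$ and may change from line to line. Given a small parameter $\eps$, we write $A\la B$ or $B\ga A$ for $A\le C\eps^{-N}B$.

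\subsection*{Shapes.}
Let $\cR:=\MRG(S_g\setminus\vg;\Delta)$ be the space of \cite[\S7]{AHC22}. A point of $\cR$ consists of a metric ribbon graph spine for each component of $S_g\setminus\vg$, such that the two sides of each $\gamma_i$ have the same length $L_i$ and $\sum L_i=1$. For $\va\in\Mod_g\cdot\vg$, the rescaled spine of $X\setminus\va$ is a point $\RSC_{\va}(X)\in\cR$; edges are measured by their projections to the boundary. We write $\Kon$ for the normalized fibered Kontsevich measure on $\cR$, define $\|f\|$ as in the introduction, and write $\ell_X$ for total length.

\begin{theorem}[\cite{Mir08b}, {\cite[\S7]{AHC22}}]\label{theo:old}
There is $n_{\vg}(X)>0$ such that, for $f$ continuous and compactly supported on $\cR$,
\[
\lim_{L\to\infty}L^{-h}\sum_{\va\in\Mod_g\cdot\vg,\ \ell_X(\alpha)\le L}f(\RSC_{\va}(X))=n_{\vg}(X)\int f\,d\Kon .
\]
\end{theorem}

We use this theorem only to identify our main term.

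\subsection*{Train tracks.}
We refer to \cite{PH92} for the following facts. By a \emph{track} we mean a trivalent, birecurrent train track whose complementary regions are trigons. It has $m$ switches and $m+h$ branches. There are finitely many tracks up to $\Mod_g$, each with finite stabilizer, and we fix representatives. The weight space $W(\tau)$ has dimension $h$ and carries the Thurston symplectic form. Let $P(\tau)$ be its open cone of positive weights, and let $|w|$ be the $\ell^1$ norm. The closure of $P(\tau)$ embeds in $\ML_g$, with integer points corresponding to integral multi-curves. The Thurston measure $\mu$ is Lebesgue measure, normalized so that the integer lattice has covolume one.

Dehn--Thurston coordinates provide finitely many \emph{base tracks} whose open cones are disjoint and whose closed cones cover $\ML_g$. The train paths of a base track lift to uniform quasi-geodesics in $\widetilde X$. The function $\ell_X$ is convex on the cone of any track \cite[Appendix A]{Mir04} and Lipschitz on the closed base cones \cite{LS02}. The \emph{size} of a conical subset of a base cone is the measure of its intersection with $\{|w|\le1\}$.

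\subsection*{Flat surfaces.}
A \emph{length vector} $y$ assigns a number $y_b$ to each branch of $\tau$. It determines a \emph{prong length} $p_i(y)$ at each of the $m$ cusps, by the rule that each side of a trigon is as long as the two prongs at its ends together. We call $y$ \emph{admissible} if its entries and prongs are positive. It also determines the functional $\langle y,w\rangle=\sum y_bw_b$ on $W(\tau)$, which we denote by the same letter.

At the $i$th switch, add one to the two small half-branches and subtract one from the large one. This does not change the functional, raises $p_i$ by one, and fixes the other prongs. Counting dimensions, $y\mapsto(\langle y,\cdot\rangle,p(y))$ is an isomorphism onto $W(\tau)^*\times\RR^m$. Admissible vectors exist by transverse recurrence.

For admissible $y$ and $w\in P(\tau)$, take a rectangle of length $y_b$ and height $w_b$ for each branch. Glue the rectangles at the switches and collapse each trigon to a tripod with prongs $p_i(y)$. The result is a marked quadratic differential $q_\tau(y,w)$ with simple zeros and area $\langle y,w\rangle$. Its horizontal foliation is $w$, and its vertical foliation does not depend on $w$. The move at a switch only slides the tip of a prong, so $q_\tau(y,w)$ depends on $y$ only through its functional.

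With the prongs fixed, $(y,w)$ are period coordinates. The Masur--Veech measure is a constant multiple of $dy\,dw$, and also of the product of the Thurston measures of the two foliations \cite{Mir08a}. In moduli space it gives finite mass to $\{\text{area}\le1\}$ \cite{Mas82,Vee82}. Cutting open the $m$ horizontal prongs undoes the construction. Hence:
\begin{equation}\label{eq:recover}
\text{given $p$, a flat surface arises from $O(1)$ triples $(\tau,y,w)$ with $p(y)=p$.}
\end{equation}
This holds for marked surfaces, and also for unmarked ones if $\tau$ is taken up to $\Mod_g$.

If $\vb\in\Mod_g\cdot\vg$ has weights $\beta\in P(\tau)$, let $\Gamma(y,\vb)\in\cR$ be the rescaled critical graph of $q_\tau(y,\beta)$. It is trivalent, and its combinatorics do not depend on $y$. Before rescaling, each edge consists of two prongs and a train path. So multiplying the entries and prongs of $y$ by factors $1+O(\delta)$ moves $\Gamma(y,\vb)$ by $O(\delta)$ within its facet.

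\subsection*{Unzipping.}
Fix $\tau$, an admissible $y$, and $p'>p(y)$. For almost every $w\in P(\tau)$ the horizontal singular leaves of $q_\tau(y,w)$ are infinite. Cut the $i$th one open to length $p_i'$. If $p'$ avoids a countable union of hyperplanes, no two tips lie on one tie, and we obtain a track $\sigma$ with an admissible vector $y^\flat_\sigma$ whose prongs are $p'$. We say that $\sigma$ is obtained by \emph{unzipping to $p'$}.

The carrying map $A_\sigma\colon W(\sigma)\to W(\tau)$ is a composition of splits and shifts. It therefore preserves the symplectic forms and the integer lattices, and $\langle y_\sigma^\flat,w\rangle=\langle y,A_\sigma w\rangle$. Any positive weights on $\sigma$ reproduce the same cuts. Thus the cones $P(\sigma)$, viewed in $\ML_g$, are disjoint and fill $P(\tau)$ up to measure zero.

Suppose $y$ lies in a fixed compact set of admissible vectors and $p'\in[t,2t]^m$. The entries of $y^\flat_\sigma$ are at most $4t$. So $\|A_\sigma\|=O(t)$, and $\|A_\sigma^{-1}\|=O(t)$ because $A_\sigma$ is symplectic. Each cone has size at least $ct^{-h}$, so there are $O(t^h)$ of them.

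\begin{lemma}\label{lem:edges}
Let $B\ge1$ and $0<\eps<1$. Among the integer points $\beta\in\overline{P(\tau)}$ with $|\beta|\le B$, only $O(\eps B^h+B^{h-1})$ have a zero weight or a critical edge that crosses fewer than $\eps B$ branches.
\end{lemma}

\begin{proof}
We may assume $\eps B\ge1$. Fix an admissible $y$ and unzip to $p'\in[t,2t]^m$, where $t=C\eps B$. The points of the open cones $P(\sigma)$ have all edges of length at least $2t$, so they are not exceptional if $C$ is large. In the coordinates of $\sigma$, the convex set $\{w\in P(\sigma):\langle y^\flat_\sigma,w\rangle\le CB\}$ contains a ball of radius $c/\eps$. It therefore contains at least $1-O(\eps)$ times its volume in integer points. Sum over $\sigma$, and compare with the number of integer points of $\{w\in\overline{P(\tau)}:\langle y,w\rangle\le CB\}$, which is its volume plus $O(B^{h-1})$.
\end{proof}

\subsection*{Balanced cones.}
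For each base track $\tau_0$ fix a small ball $\mathcal Y$ of admissible vectors with a common prong vector.

\begin{lemma}\label{lem:balanced}
There is $\kappa_0=\kappa_0(g)\in(0,1]$ with the following property. Let $t$ be large and $0<\eps<1$. For $(y_0,p)\in\mathcal Y\times[1,2]^m$, unzip $(\tau_0,y_0)$ to $tp$. On average over $(y_0,p)$, the cones $P(\sigma)$ for which $y_\sigma^\flat$ has an entry below $\eps t$ have total size $O(\eps^{\kappa_0})$.
\end{lemma}

\begin{proof}
For a representative track $\tau$, put $V_\tau(y):=\mu\{w\in P(\tau):\langle y,w\rangle\le1\}$. Let $D_\tau$ be the bounded polytope of admissible $y$ with $p(y)\in[1,2]^m$. For fixed $p$, the piecewise affine map
\[
(y_0,w)\mapsto(y^\flat_\sigma/t,\ tA_\sigma^{-1}w)
\]
preserves volume and the pairing. It is boundedly many to one by \eqref{eq:recover}. The average in question is therefore at most a constant times
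\[
\sum_\tau\int_{D_\tau\cap\{\min_by_b<\eps\}}V_\tau(y)\,dy .
\]
By H\"older's inequality it suffices to show that $V_\tau\in L^r(D_\tau)$ for some $r>1$.

By \eqref{eq:recover} and the finiteness of the Masur--Veech measure, $V_\tau\in L^1(D_\tau)$. Triangulating $P(\tau)$ writes $V_\tau$ as a sum of reciprocals of products of linear forms that are positive on $D_\tau$. Consider a simplex of the barycentric subdivision of $\overline{D_\tau}$, with barycentric coordinates $t_0,\dots,t_d$ ordered by the dimensions of the corresponding faces. On it, each such form is comparable to $t_j+\dots+t_d$ for some $j$. The substitution $t_j+\dots+t_d=x_1\cdots x_j$, with $x\in[0,1]^d$, makes the forms and the Jacobian comparable to monomials. Integrability of a monomial is an open condition on its exponents.
\end{proof}

Now let $\eps$ be small and $T$ large, with $\eps\ge T^{-a}$ for a sufficiently small $a=a(g)>0$. For each base track choose $(y_0,p)$ so that the bound of Lemma \ref{lem:balanced} holds both at $t=\eps^{-2}$ and at $t=T$. Each track $\sigma$ at scale $T$ is an unzipping of a unique \emph{parent} $\sigma_0$ at scale $\eps^{-2}$. We call $\sigma$ \emph{good} if:
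\begin{enumerate}
\item[(a)] the entries of $y^\flat_\sigma$ are at least $\eps T$;
\item[(b)] the entries of $y^\flat_{\sigma_0}$ are at least $1/\eps$;
\item[(c)] some point of $P(\sigma)$ has weights $w$ on $\sigma_0$ with $\min_bw_b\ge\eps^{h+1}|w|$.
\end{enumerate}
In a parent satisfying (b), the points that violate the inequality in (c) account for a proportion $O(\eps)$ of the size. So \emph{the complement of the good cones has size $O(\eps^{\kappa_0})$}. None of these choices depends on $X$.

\section{Lengths and spines on balanced cones}\label{sec:hyp}

\subsection*{Outline of this section.}
We show that on a track with long branches the hyperbolic geometry is modeled by a single length vector. We then show that these vectors do not concentrate.

\subsection*{Linearization.}

\begin{proposition}\label{prop:linear}
Let $\sigma$ be obtained by unzipping a base track to prongs in $[t,2t]$, and suppose that the entries of $y_\sigma^\flat$ are at least a large number $R$. There is an admissible vector $y_\sigma=y_\sigma(X)$, with entries and prongs comparable to those of $y_\sigma^\flat$, such that:
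\begin{enumerate}
\item $|\ell_X(w)-\langle y_\sigma,w\rangle|\le Ce^{-cR}|w|$ for $w\in P(\sigma)$;
\item if $\va\in\Mod_g\cdot\vg$ lies in $P(\sigma)$, then $\RSC_{\va}(X)$ and $\Gamma(y_\sigma,\va)$ lie in the same facet, at distance $O(1/R)$;
\item if $\ell_X$ is differentiable at $w\in P(\sigma)$ and $\min_bw_b\ge\rho|w|$, then its differential there is within $Ce^{-cR}/\rho$ of $y_\sigma$ in $W(\sigma)^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Map $\sigma$ to the base track by the carrying map and lift to $\widetilde X$. All choices below are equivariant. Train paths become uniform quasi-geodesics, and each branch has endpoints at least $cR$ apart. The geodesics of all train paths through a branch $b$ pass within $O(1)$ of both its endpoints. Hence they all pass within $Ce^{-cR}$ of one point $m_b$, which lies within $O(1)$ of the middle of $b$.

Consider a switch $v$ at which $b$ is large and $b',b''$ are small. Give the half-branch of $b$ the length $d(m_b,v)$. Give that of $b'$ the length $d(m_b,m_{b'})-d(m_b,v)$, and similarly for $b''$. Adding half-branches defines $y_\sigma$. A closed train path $b_1\cdots b_n$ then has $y_\sigma$-length exactly $\sum d(m_{b_i},m_{b_{i+1}})$, which is its hyperbolic length up to $O(ne^{-cR})$. By density of multi-curves this proves (1). Part (3) follows, since $\ell_X-y_\sigma$ is convex and is $O(e^{-cR}|w|)$ on a ball of radius $c\rho|w|$ about $w$.

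Distance along a quasi-geodesic is additive up to $O(1)$ per subdivision point. So each entry of $y_\sigma$ is the distance between the endpoints of its branch, up to $O(1)$. Choose a point $o$ in each trigon of the lifted base track. The three sides of the corresponding trigon of $\sigma$ pass within $O(1)$ of $o$, and each has $O(1)$ branches. It follows that each prong of $y_\sigma$ is the distance from $o$ to its cusp, up to $O(1)$. This proves admissibility and comparability.

For (2), the three sides of a trigon are followed by three lifts of $\alpha$. These bound a common complementary region and pass within $O(1)$ of $o$. Any two of them travel together along a prong, so they come within $Ce^{-cR}$ of each other. Adjacent lifts at distance less than $\log\sqrt3$ are joined by an arc dual to an edge of the spine \cite[Lemma 2.3]{AHC22}. Thus the arcs dual to $\Gamma(y_\sigma,\va)$ are dual to edges of the spine. They form a maximal arc system, so the two ribbon graphs agree.

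The hexagon cut out by three such arcs is close to an ideal triangle. The vertex of the spine inside it is therefore at bounded distance from all three lifts, and hence from $o$. So the edge of the spine between the trigons of $o$ and $o'$ has weight $d(o,o')+O(1)$. If the corresponding critical edge crosses $n\ge1$ branches, its $y_\sigma$-length is $d(o,o')+O(n)$ and is at least $cnR$. The ratio of the two lengths is $1+O(1/R)$.
\end{proof}

\subsection*{Non-concentration.}
Write each good track as $\sigma=g_\sigma\tau$, with $g_\sigma\in\Mod_g$ and $\tau$ a representative, which we call its \emph{type}. Identify $W(\sigma)$ with $W(\tau)$, and identify $W(\tau)$ and its dual with $\RR^h$ by an integral basis. Then $c\eps T\le|y_\sigma|\le CT$. In the rest of this section and in the next, norms on $\RR^h$ are Euclidean. Let
\[
\theta(y,z):=\frac{|y\wedge z|}{|y||z|}
\]
be the sine metric on projective space.

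\begin{proposition}\label{prop:frostman}
For every $z\ne0$ and $T^{-2}\le\rho\le1$, the number of good $\sigma$ of type $\tau$ with $\theta(y_\sigma,z)\le\rho$ is $\la T^h\rho^s$.
\end{proposition}

\begin{proof}
There are $\la1$ parents, so fix one, $\sigma_0$. Let $M_\sigma\colon W(\sigma_0)^*\to W(\tau)^*$ be the transpose of the carrying map. It is symplectic, and it and its inverse have norm $O(T)$. Put $v_\sigma:=M_\sigma^{-1}y_\sigma$.

We first show that $|v_\sigma-y_{\sigma_0}|\le1$. Take the point in (c), scaled to have norm one on $\sigma_0$, and add to it a generic point whose weights on $\sigma$ are all comparable to $1/T$. At the sum, Proposition \ref{prop:linear}(3) applies to both $\sigma_0$ and $\sigma$, in each case with ratio $\min_bw_b/|w|\ga1$. Hence $|v_\sigma-y_{\sigma_0}|\la e^{-c/\eps}+Te^{-c\eps T}$, which gives the claim for small $\eps$.

Let $\mathcal B$ be the ball of radius $3$ about $y_{\sigma_0}$ in $W(\sigma_0)^*$. We next show that the ellipsoids $M_\sigma\mathcal B$ have bounded overlap. The entries of $y_{\sigma_0}$ are large, so every $v\in\mathcal B$ is represented by an admissible vector with prongs $p(y_{\sigma_0})$. Suppose $z'=M_\sigma v$, and fix $w\in P(\tau)$. Rescale the rectangles of $\sigma_0$ horizontally to the lengths $v$. The cuts that define $\sigma$ persist, so $z'$ has an admissible representative and
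\[
q_{\sigma_0}(v,M_\sigma^{\mathsf t}w)=g_\sigma\cdot q_\tau(z',w).
\]
The marked surface $q_\tau(z',w)$ does not depend on $\sigma$. By \eqref{eq:recover} there are $O(1)$ possibilities for $g_\sigma^{-1}\sigma_0$, hence for $g_\sigma$, hence for $\sigma$.

Finally, put $r:=\rho T\in[1/T,T]$. Let $D_\sigma$ be the intersection of the ball of radius $r$ with the image under $M_\sigma$ of the unit ball. Up to bounded factors, the singular values of $M_\sigma$ come in $s$ pairs $\lambda,1/\lambda$ with $1\le\lambda\le CT$. For each pair, $\min(\lambda,r)\min(1/\lambda,r)\ge c\rho$. So $D_\sigma$ has volume at least $c\rho^s$.

Since $|v_\sigma|=O(\eps^{-2})$, the ellipsoid $M_\sigma\mathcal B$ contains $(1+t)y_\sigma+D_\sigma$ for all $|t|\le c\eps^2$. Among these sets are $\ga1/\rho$ disjoint ones. If $\theta(y_\sigma,z)\le\rho$, they all lie in a fixed cylinder about $\RR z$ of length $O(T)$ and radius $O(r)$. By bounded overlap, the number of such $\sigma$ is $\la T^h\rho^{h-1}/\rho^{s-1}=T^h\rho^s$.
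\end{proof}

\section{A bilinear estimate}\label{sec:bilinear}

\subsection*{Outline of this section.}
We prove the estimate that controls high frequencies. This section involves no surfaces. In it, $L:=T^{24/5}$, and $\la$ allows a factor $CK^N$. We write $e(x)=e^{2\pi ix}$.

\subsection*{Statement of the main result.}

\begin{proposition}\label{prop:bilinear}
Let $K,\Lambda,V\ge1$. Let $Y$ be a finite family in $\RR^h$ with $T/K\le|y|\le KT$ and
\begin{equation}\label{eq:frost}
\#\{y\in Y:\theta(y,z)\le\rho\}\le KT^h\rho^s\qquad(z\neq0,\ T^{-2}\le\rho\le1).
\end{equation}
Let $\Phi(t)=\int\widehat\Phi(\xi)e(\xi t)\,d\xi$, where $|\widehat\Phi|\le1$ and $\widehat\Phi$ is supported in $\Lambda/L\le|\xi|\le1/V$. Then for all coefficients $|a(\beta)|\le1$ supported on $\{\beta\in\ZZ^h:|\beta|\le KL/T\}$,
\[
\Big|\sum_{y\in Y}\sum_\beta a(\beta)\Phi(\langle y,\beta\rangle)\Big|\la L^{h-1}\big(\Lambda^{-1}+V^{-1/2}+T^{-1/10}\big).
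\]
\end{proposition}

We may assume that $T$ is large and $K\le T^{1/5}$, since otherwise the trivial bound $\la L^h$ suffices. By \eqref{eq:frost} with $\rho=T^{-2}$, the family $Y$ splits into $O(K)$ families that are $T^{-2}$-separated for $\theta$. So we assume throughout that $Y$ is separated.

\subsection*{Rich sectors.}
Let $\theta_y(z,z')$ be the $\theta$-distance between the projections of $z$ and $z'$ to $y^\perp$. Then
\begin{equation}\label{eq:sine}
\theta_y(z,z')\,\theta(y,z)\,\theta(y,z')=\frac{|y\wedge z\wedge z'|}{|y||z||z'|},
\end{equation}
and the right side is symmetric in the three vectors. The \emph{sector} at $y$ with axis $z$ and aperture $\delta$ is $\{z'\notin\RR y:\theta_y(z,z')\le\delta\}$. It lies within $\delta$ of a projective line. A sector is \emph{$x$-rich} if it has aperture $x^2/L$ and contains at least $x^{s-2/3}$ points of $Y$. Let $R(x)$ be the number of pairs $(y,y')\in Y^2$ such that $y'$ lies in an $x$-rich sector at $y$.

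\begin{lemma}\label{lem:rich}
There is $x_0=x_0(h)$ such that $R(x)=O(K^2T^{2h}x^{-14/9})$ for $x_0\le x\le T^2$.
\end{lemma}

\begin{proof}
Put $\delta:=x^2/L$ and $M:=x^{s-2/3}\ge x^{7/3}$. If $\delta\ge T^{-2}$, cover a sector by $O(1/\delta)$ balls of radius $\delta$. By \eqref{eq:frost}, the number of its points is at most
\[
CKT^{2s}\delta^{s-1}\le CK\,T^{32/15-4s/5}M\le CKT^{-4/15}M<M,
\]
so $R(x)=0$. If $\delta<T^{-2}$, a sector has $O(T^2)$ points by separation. We may thus assume that $\delta=O(1/M)$.

Fix $y$. Take a maximal family of $x$-rich sectors at $y$ with axes more than $\delta$ apart, and double their apertures. The doubled sectors have bounded overlap and cover all $x$-rich sectors at $y$. Each is covered by $M/2$ balls of radius $O(1/M)$, so at least half of its points share a ball with another of its points. Therefore $R(x)$ is at most a constant times the number of pairs $(y,y')$ for which some $z\in Y\setminus\{y,y'\}$ satisfies
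\[
\theta(y',z)\le C/M,\qquad\theta_y(y',z)\le4\delta .
\]
For such a pair, let $x'$ be the power of two with $1/(2x')<\theta(y',z)\le1/x'$. Then $cx^{7/3}\le x'\le T^2$. If $x_0$ is large then $x'\geq 8x^2$, and \eqref{eq:sine} gives
\[
\theta_{y'}(y,z)\le4\delta/\theta(y',z)\le8\delta x'\le x'^2/L .
\]
So $y$ lies in the sector at $y'$ with axis $z$ and aperture $x'^2/L$. Given $y'$ and $x'$, there are at most $KT^hx'^{-s}$ choices of $z$. Each of these sectors is either $x'$-rich or has fewer than $x'^{s-2/3}$ points. Hence
\[
R(x)\le C\sum_{x'}\big(K^2T^{2h}x'^{-2/3}+R(x')\big),
\]
where $x'$ runs over the powers of two in $[cx^{7/3},T^2]$ and $C$ does not depend on $x_0$.

We conclude by downward induction on $x$. If the lemma holds at every such $x'$ with constant $C_1$, and $x_0$ is large in terms of $C_1$, then $R(x')\le K^2T^{2h}x'^{-2/3}$. The displayed inequality then gives the lemma at $x$ with a constant that depends only on $h$. We take this constant as $C_1$.
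\end{proof}

\subsection*{Integer vectors near planes.}
Put $B:=KL/T$. For distinct $y,y'\in Y$, let $\nu(y,y')$ be the length of a shortest non-zero integer vector within $2/B$ of the plane spanned by $y$ and $y'$. Put $u(y,y'):=T/\nu(y,y')\le T$.

\begin{lemma}\label{lem:moment}
We have $\sum_{y\ne y'}\big(\theta(y,y')^{-2}+u(y,y')^2\big)\la T^{2h}$.
\end{lemma}

\begin{proof}
The first sum is bounded by \eqref{eq:frost} and a dyadic decomposition, since $s>2$. For the second it suffices to show that, for large $U\le T$, there are $\la T^{2h}U^{-7/3}$ pairs with $U\le u<2U$.

By \eqref{eq:frost} we may discard the pairs with $\theta(y,y')\le1/U$. For any other pair, let $n$ realize $\nu$, so that $T/(2U)<|n|\le T/U$. After possibly exchanging $y$ and $y'$, we have $\theta(y,n)\ge1/(2U)$. With $x:=U^{3/2}$,
\[
\theta_y(n,y')\le\frac{2/B}{|n|\,\theta(y,n)}\le\frac{8U^2}{L}\le\frac{x^2}{L}.
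\]
So $y'$ lies in one of $O((T/U)^h)$ sectors at $y$ of aperture $x^2/L$, whose axes are the integer vectors of length at most $T/U$. The sectors that are not $x$-rich account for $\la T^{2h}U^{-2s}x^{s-2/3}\le T^{2h}U^{-5/2}$ pairs. By Lemma \ref{lem:rich}, the others account for $\la T^{2h}U^{-7/3}$ pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bilinear}]
Choose a Schwartz function $\varphi\ge0$ on $\RR^h$ that is at least one on the unit ball and has Fourier transform supported in the unit ball. By Cauchy--Schwarz and Poisson summation, the square of the sum is at most
\[
CB^h\sum_{\beta\in\ZZ^h}\varphi(\beta/B)\Big|\sum_y\Phi(\langle y,\beta\rangle)\Big|^2\le CB^{2h}\sum_{y,y'}\sum_{n\in\ZZ^h}m_n(y,y').
\]
Here $m_n(y,y')$ is the area of the set of $(\xi,\xi')\in(\operatorname{supp}\widehat\Phi)^2$ with $|\xi y-\xi'y'-n|\le1/B$. It suffices to prove that
\[
\sum_{y,y',n}m_n(y,y')\la T^{2h}L^{-2}\big(\Lambda^{-2}+V^{-1}+T^{-1/5}\big).
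\]
Note that, given $\xi$ and $n$, the variable $\xi'$ is confined to an interval of length $2/L$.

\emph{Terms with $y=y'$.} Only $\la T$ vectors $n$ occur, each with $m_n=O(1/L)$. The total is $\la T^{h+1}/L\le T^{2h}L^{-2}T^{-1/5}$, because $h\ge6$.

\emph{Terms with $y\ne y'$ and $n=0$.} These require $\theta(y,y')\le1/(L|\xi|)$. By \eqref{eq:frost} and separation, this holds for $\la T^{2h}(L|\xi|)^{-3}$ pairs. Integrating over $|\xi|\ge\Lambda/L$ gives $\la T^{2h}L^{-2}\Lambda^{-2}$.

\emph{Terms with $y\ne y'$ and $n\ne0$.} Write $\theta,\nu,u$ for the values at $(y,y')$. Each $m_n$ is $O(B^{-2}/|y\wedge y'|)\la L^{-2}/\theta$. The vectors $n$ that occur lie within $1/B$ of a parallelogram of diameter $\la T/V$ and area $\la\theta T^2/V^2$. They are $\nu$-separated, and none occurs unless $\nu\la T/V$. So there are $\la u/V+\theta u^2/V^2$ of them, and
\[
\sum_{n\ne0}m_n(y,y')\la L^{-2}\Big(\frac{u}{V\theta}+\frac{u^2}{V^2}\Big)\le\frac{\theta^{-2}+2u^2}{L^2V}.
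\]
Lemma \ref{lem:moment} completes the proof.
\end{proof}

\section{Counting in a train track chart}\label{sec:chart}

\subsection*{Outline of this section.}
We use exponential mixing to count multi-curves in a single chart, weighted by the shapes of their critical graphs. This will control the low frequencies.

\subsection*{Exponential mixing.}
Let $g_B:=\operatorname{diag}(B,1/B)$. The following is a consequence of the spectral gap of Avila and Resende \cite{AR12} and of Ratner's estimates \cite{Rat87}; see also \cite[Appendix B]{AGY06}.

\begin{theorem}\label{theo:mixing}
There is $\kappa'=\kappa'(g)>0$ with the following property. Let $\Psi_1,\Psi_2$ be functions on the unit area locus of the principal stratum in moduli space. Suppose that $M_i$ bounds both $|\Psi_i|$ and the Lipschitz constant of $\Psi_i$ along the orbits of $\mathrm{SO}(2)$. Then for $B\ge1$, with respect to the Masur--Veech probability measure,
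\[
\int(\Psi_1\circ g_B)\Psi_2=\int\Psi_1\int\Psi_2+O(M_1M_2B^{-\kappa'}).
\]
\end{theorem}

\subsection*{The weighted count.}
For a Lipschitz function $\varphi$, let $\|\varphi\|$ be the sum of its supremum norm and its Lipschitz constant.

\begin{proposition}\label{prop:chart}
There are $\kappa_1=\kappa_1(g)\in(0,1]$ and a non-zero finite measure $I$ on $\cR$, depending only on $\vg$, with the following property. Let $K\ge2$, and let $y$ be a length vector on a track $\tau$ with entries and prongs in $[1/K,K]$. Let $\varphi$ be a Lipschitz function on $P(\tau)$ supported in $|w|\le K$. Then for $B\ge1$,
\[
\sum_{\substack{\vb\in\Mod_g\cdot\vg\\ \beta\in P(\tau)}}\varphi(\beta/B)f(\Gamma(y,\vb))=B^hI(f)\int\varphi\,d\mu+O\big(K^N\|\varphi\|\|f\|B^{h-\kappa_1}\big).
\]
\end{proposition}

\begin{proof}
A binding pair of measured foliations $(G,\lambda)$ consists of the vertical and horizontal foliations of a unique marked differential $q(G,\lambda)$ \cite{GM91}. Let $\mathcal G$ be the set of $G$ for which $q(G,\gamma)$ exists and has simple zeros, and let $\Gamma(G)\in\cR$ be its rescaled critical graph. The edge lengths and the twists of the cylinders are real period coordinates. In them, $\Stab(\vg)\backslash\mathcal G$ is a finite union of polyhedral cones modulo finite groups, and $\mu$ is a multiple of Lebesgue measure on each. We take $I$ to be a constant multiple of the pushforward under $\Gamma$ of $\mu$ restricted to $\{i(G,\gamma)\le1\}$ in this quotient. The graphs with an edge shorter than $\eps$ have $I$-measure $O(\eps)$.

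\emph{Cutting off.} Assume $\|\varphi\|,\|f\|\le1$, and let $\eps<1/K$. Multiply $\varphi$ and $f$ by Lipschitz cutoffs, so that they vanish when a weight or an edge is smaller than $\eps$ and are unchanged when all are at least $2\eps$. Their norms become $O(1/\eps)$. By Lemma \ref{lem:edges}, both the sum and the main term change by $O(K^N(\eps+1/B)B^h)$.

\emph{Averaging and unfolding.} Consider the vectors $y'$ with $p(y')=p(y)$ and $|y'-y|\le\eps^3$. They parametrize an open set of vertical foliations. Let $\rho$ be a probability density on it, with respect to $\mu$, with $\|\rho\|\la1$. Replacing $y$ by $y'$ changes $f(\Gamma(y,\vb))$ by $O(\eps)$. Define $\Psi(q_\tau(y',w)):=\rho(y')\varphi(w)$, extend it by zero, and let $\widehat\Psi$ be the sum of its $\Mod_g$-translates. Average our sum over $y'$, write $\vb$ as a translate of $\vg$, and rescale the vertical foliation by $B$. Up to an error $O(K^N\eps B^h)$, the sum becomes a constant multiple of
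\begin{equation}\label{eq:unfold}
B^h\int_{\Stab(\vg)\backslash\mathcal G}\widehat\Psi\big(g_Bq(G,\gamma)\big)f(\Gamma(G))\,d\mu(G).
\end{equation}
Only areas $i(G,\gamma)$ with $1\la i(G,\gamma)\la1$ contribute.

Call a deformation of flat surfaces \emph{$v$-slow} if the period of every path between zeros changes at a rate at most $v$ times the length of the path. On the support of $\Psi$, the coordinates $y'_b$ and $w_b$ are, up to additive constants, real and imaginary periods of paths of length $\la1$. By \eqref{eq:recover}, $\widehat\Psi$ has $O(1)$ non-zero terms at each point. So $|\widehat\Psi|\la1$, and $\widehat\Psi$ changes at a rate $\la v$ along $v$-slow deformations. In particular this applies to rotation and scaling. Let $\overline\Psi(A)$ be the mean of $\widehat\Psi$ over the surfaces of area $A$. It has Lipschitz constant $\la1$.

\emph{Thickening.} A surface $q(G,\gamma)$ that contributes to \eqref{eq:unfold} has cylinders of height one and critical edges of length $\ga1$ and $\la1$. Cutting up its cylinders triangulates it by saddle connections of length $\la1$, into triangles of area $\ga1$. This triangulation persists in a ball of radius $\ga1$ in period coordinates. Write $q(\mathbf a,\mathbf b)$ for the surface with real periods $\mathbf a$ and imaginary periods $\mathbf b$, with $\mathbf b=\mathbf b_0$ corresponding to $\gamma$. A partition of unity writes the integral in \eqref{eq:unfold} as a sum of $\la1$ integrals
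\begin{equation}\label{eq:piece}
\int\widehat\Psi\big(g_Bq(\mathbf a,\mathbf b_0)\big)\chi(\mathbf a)\,d\mathbf a,
\end{equation}
where $\|\chi\|\la1$ and $\chi$ is supported in the inner half of such a ball.

Vary $\mathbf b$ at unit speed. The velocity is represented on each triangle, in flat coordinates $(x_1,x_2)$, by a constant form $u_1dx_1+u_2dx_2$ with $|u_i|\la1$. In the flat coordinates of $g_Bq$, the velocity is $B^{-2}u_1dx_1+u_2dx_2$. So the deformation of $g_Bq$ is $v$-slow with $v\la1$, uniformly in $B$. Let $\delta$ be smaller than the radius of the ball, and let $\rho'$ be a standard bump density on $|\mathbf b-\mathbf b_0|\le\delta/2$. Averaging \eqref{eq:piece} over $\mathbf b$ with respect to $\rho'$ changes it by $\la\delta$.

The result is the integral over moduli space of $(\widehat\Psi\circ g_B)\widehat\Theta$, where $\widehat\Theta$ is the pushforward of $\chi(\mathbf a)\rho'(\mathbf b)$. This pushforward has $\la1$ terms at each point. Indeed, a saddle connection of length $\la1$ crosses $\la1$ triangles, so its holonomy is an integer combination of edges with coefficients $\la1$. Its holonomy and initial point determine it up to $O(1)$ choices. Hence there are $\la1$ such saddle connections, and $\la1$ triangulations by them. It follows that $\widehat\Theta$ and its Lipschitz constant under rotation are $\la\delta^{-N}$.

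Apply Theorem \ref{theo:mixing} on each level set of the area, and then undo the average over $\mathbf b$. We find that \eqref{eq:piece} equals
\[
\int\overline\Psi\big(\operatorname{area}q(\mathbf a,\mathbf b_0)\big)\chi(\mathbf a)\,d\mathbf a
\]
up to an error $\la\delta+\delta^{-N}B^{-\kappa'}$.

\emph{The main term.} Add up the pieces. Since $f(\Gamma(G))$ is invariant under scaling $G$, the main term of \eqref{eq:unfold} is a constant times $B^hI(f)\int\overline\Psi(A)A^{h-1}dA$. The last integral is a constant times the Masur--Veech integral of $\Psi$, which is a constant times $\int\varphi\,d\mu$. These constants depend only on $\vg$, and we absorb them into $I$.

Finally, take $\delta$ to be a small negative power of $B$, and $\eps$ a much smaller power. If this violates $\eps<1/K$, the proposition is trivial for large $N$.
\end{proof}

\section{Equidistribution in short intervals: the general case}\label{sec:general}

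\subsection*{Outline of this section.}
We state the main theorem for arbitrary multi-curves, reduce it to a bound on high frequencies, and apply Proposition \ref{prop:bilinear}.

\subsection*{Simultaneous equidistribution.}
For a function $\psi$ on $\PML_g$, let $\|\psi\|$ be the sum of its supremum norm and its largest Lipschitz constant on the simplices $\{|w|=1\}$ of the base tracks. Put $\mu_X(\psi):=\int_{\ell_X\le1}\psi([\lambda])\,d\mu(\lambda)$ and
\[
S(L,H):=\sum_{\substack{\va\in\Mod_g\cdot\vg\\L-H<\ell_X(\alpha)\le L}}\psi([\alpha])\,f(\RSC_{\va}(X)).
\]

\begin{theorem}\label{theo:general}
There is $\kappa=\kappa(g)>0$ such that for all $X$, $\vg$, $f$, $\psi$, and $1\le H\le L$,
\[
S(L,H)=n_{\vg}(X)\big(L^h-(L-H)^h\big)\Big(\frac{\mu_X(\psi)}{\mu_X(1)}\int f\,d\Kon+O_{X,\vg}\big(\|f\|\|\psi\|H^{-\kappa}\big)\Big).
\]
\end{theorem}

We may assume that $f,\psi\ge0$ have norm at most one. We may also assume $H\le L/2$, since the remaining case follows by summing over dyadic intervals. For use in \S\ref{sec:short} we allow $H<1$, and put $H_+:=\max(H,1)$. Let $T$ be the largest power of two with $T^{24/5}\le L$, and put $B:=T^{19/5}\asymp L/T$. Let $\eps\ge T^{-a}$ be small, and form the good cones of \S\ref{sec:tracks}.

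\subsection*{Discarding bad multi-curves.}
Fix a base track $\tau_0$ and a ball $U\subset P(\tau_0)$ of diameter less than one. For the integer points $\alpha\in\overline{P(\tau_0)}$ with length in $J:=(L-H,L]$, the sets $\alpha+U$ are disjoint and lie in the shell where $\ell_X$ is within $O(1)$ of $J$. So there are $O(H_+L^{h-1})$ such points.

Suppose that $\alpha$ lies in no good open cone. Since $\|A_\sigma^{-1}\|=O(T)$, each point of $\alpha+U$ either lies in no good cone, or lies in a good cone and has a weight $O(T)$ there. Points of the first kind fill a volume $O(\eps^{\kappa_0}H_+L^{h-1})$ of the shell. By Proposition \ref{prop:linear}(1), those of the second kind fill a volume $\la T\cdot(H_+/T)B^{h-2}$ in each cone, hence $\la T^2H_+L^{h-2}$ in total. So, with $a$ small, only $O(\eps^{\kappa_0}H_+L^{h-1})$ terms of $S(L,H)$ lie outside the good cones.

\subsection*{Separating the variables.}
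Sort the good tracks into $\la1$ classes. Two tracks in a class have the same base track and type, and their values of $A_\sigma/T$ and of the length vector $y_\sigma/T$ agree up to $O(\eps^3)$. For each class choose representative values $(A,y)$ from a fixed net of $\la1$ such values. The net can be chosen uniformly for $X$ in a compact set.

Let $\chi$ be a smooth cutoff on $W(\tau)$, equal to one for $c\le|w|\le C/\eps$ and supported in $c/2\le|w|\le2C/\eps$. The constants are chosen so that $\chi(w/B)=1$ when $w\in P(\sigma)$ and $L/4\le\langle y_\sigma,w\rangle\le2L$. For integer points $\beta\in P(\tau)$ put
\[
a_\sigma(\beta):=\chi(\beta/B)\,\psi([A\beta])\sum_{\vb}f(\Gamma(y,\vb)),
\]
where $\vb$ runs over the $O(1)$ elements of $\Mod_g\cdot\vg$ with weights $\beta$. Put $a_\sigma=0$ elsewhere. This sequence is non-negative and bounded, and \emph{it depends only on the class of $\sigma$}.

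We have $|A_\sigma\beta|\ge c\eps T|\beta|$, and the entries and prongs of $y_\sigma$ are at least $c\eps T$. Together with Proposition \ref{prop:linear}(2), this gives
\begin{equation}\label{eq:frozen}
S(L,H)=\sum_{\sigma\text{ good}}\ \sum_{\beta:\ \ell_X(g_\sigma\beta)\in J}a_\sigma(\beta)+O(\eps^{\kappa_0}H_+L^{h-1}).
\end{equation}
By Proposition \ref{prop:linear}(1), $|\ell_X(g_\sigma\beta)-\langle y_\sigma,\beta\rangle|\le1/L$ on the support of $a_\sigma$.

\subsection*{Low frequencies.}
Let $1/L\le V\le H$ and $\Lambda\ge1$. Take Selberg's majorant of the $1/L$-neighborhood of $J$, and his minorant of $J$ shortened by $1/L$ at both ends \cite{Vaa85}. These are continuous functions $\Phi^\pm$ with
\[
\int|\Phi^\pm-\mathbf 1_J|=O(V),\qquad\operatorname{supp}\widehat{\Phi^\pm}\subseteq[-1/V,1/V],\qquad|\widehat{\Phi^\pm}|=O(H).
\]
The double sum in \eqref{eq:frozen} lies between the two sums $\sum_{\sigma,\beta}a_\sigma(\beta)\Phi^\pm(\langle y_\sigma,\beta\rangle)$.

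Let $\Phi$ be either function. Using a smooth cutoff in frequency, write $\Phi=\Phi_{\rm lo}+\Phi_{\rm hi}$, with Fourier transforms supported in $|\xi|\le2\Lambda/L$ and $|\xi|\ge\Lambda/L$ respectively. Then $\Phi_{\rm lo}=O(H\Lambda/L)$ and $\Phi_{\rm lo}'=O(H\Lambda^2/L^2)$. Apply Proposition \ref{prop:chart} to the length vector $y/T$ and the function
\[
\varphi(w)=\chi(w)\psi([Aw])\Phi_{\rm lo}(\langle y_\sigma,Bw\rangle),\qquad\|\varphi\|\la H\Lambda^2/L .
\]
There are $O(T^h)$ tracks. So, up to an error $\la HL^{h-1}\Lambda^2T^{-\kappa_1}$, the part of the sum coming from $\Phi_{\rm lo}$ is
\[
I(f)\sum_\sigma\int_{P(\sigma)}\chi(w/B)\psi([Aw])\Phi_{\rm lo}(\langle y_\sigma,w\rangle)\,d\mu(w).
\]

Integrate along rays, parametrized by $t=\langle y_\sigma,w\rangle$. On each ray the density $t^{h-1}\chi$ is smooth, is $\la L^{h-1}$, and has Fourier transform $\la L^h(L|\xi|)^{-2}$. So replacing $\Phi_{\rm lo}$ by $\Phi$ costs $\la HL^{h-1}/\Lambda$ in total, and replacing $\Phi$ by $\mathbf 1_J$ costs $\la VL^{h-1}$. What remains is $I(f)(L^h-(L-H)^h)(\mu_X(\psi)+O(\eps^{\kappa_0}))$. We have proved that
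\begin{multline}\label{eq:reduction}
\big|S(L,H)-I(f)\mu_X(\psi)\big(L^h-(L-H)^h\big)\big|\\
\le C\eps^{\kappa_0}H_+L^{h-1}+C\eps^{-N}HL^{h-1}\Big(\frac VH+\frac1\Lambda+\frac{\Lambda^2}{T^{\kappa_1}}\Big)+\max_\pm|E^\pm|,
\end{multline}
where
\[
E^\pm:=\sum_{\sigma\text{ good}}\sum_\beta a_\sigma(\beta)\Phi^\pm_{\rm hi}(\langle y_\sigma,\beta\rangle).
\]

\subsection*{High frequencies.}

\begin{proof}[Proof of Theorem \ref{theo:general}]
For bounded $H\ge1$ the claim follows from the bound $S(L,H)=O(HL^{h-1})$. For large $H$ take
\[
V=H^{1/2},\qquad\Lambda=H^{\kappa_1/20},\qquad\eps=H^{-a'},
\]
with $a'=a'(g)>0$ small. By Proposition \ref{prop:frostman}, the vectors $y_\sigma$ of one class satisfy the hypotheses of Proposition \ref{prop:bilinear} with $K\la1$. They share one sequence $a_\sigma$, and $T^{24/5}\asymp L$. Applying that proposition to $\Phi_{\rm hi}^\pm/(CH)$ and summing over classes gives
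\[
|E^\pm|\la HL^{h-1}\big(\Lambda^{-1}+V^{-1/2}+T^{-1/10}\big).
\]
Since $T\ge cH^{1/5}$, every term on the right of \eqref{eq:reduction} is $O(H^{1-\kappa}L^{h-1})$ for some $\kappa=\kappa(g)>0$, provided $a'$ is small enough.

It remains to identify $I$. Take $\psi=1$, $H=L$, and $f$ continuous, compactly supported, and of finite norm. Comparison with Theorem \ref{theo:old} gives $\mu_X(1)\,I=n_{\vg}(X)\,\Kon$.
\end{proof}

Theorem \ref{theo:main} is the case in which $\vg$ is a non-separating curve and $\psi=1$.

\section{Shrinking intervals}\label{sec:short}

\subsection*{Outline of this section.}
Below unit scale, the count depends on the arithmetic of the vectors $y_\sigma(X)$. These are close to shear coordinates of $X$. We use this fact to prove the general forms of Theorems \ref{theo:ae} and \ref{theo:sharp}.

\subsection*{Shear coordinates.}
Almost every $\lambda\in P(\sigma)$ has maximal support. For such $\lambda$, the Thurston form identifies the differential of $\ell_X$ with the shearing cocycle of $X$, and one has the following.

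\begin{theorem}[\cite{Bon96,Bon97,SB01}]\label{theo:shear}
Let $\lambda\in P(\sigma)$ have maximal support. For every $X\in\T_g$ the function $\ell_X$ has a differential $d_\lambda(X)\in W(\sigma)^*$ at $\lambda$. The map $d_\lambda$ is a homeomorphism from $\T_g$ onto an open set, and it carries the Weil--Petersson measure to a fixed multiple of Lebesgue measure.
\end{theorem}

\subsection*{Almost every surface.}

\begin{theorem}\label{theo:ae2}
There is $\kappa=\kappa(g)>0$ such that, given $\vg$, $f$, and $\psi$, for almost every $X$ the formula of Theorem \ref{theo:general} holds for all $L\ge1$ and $L^{-\kappa}\le H\le L$, with the error term replaced by $O_{X,\vg,f,\psi}(L^{-\kappa})$.
\end{theorem}

\begin{proof}
Let $X$ range over a compact set $\mathcal K$. In \eqref{eq:reduction} take
\[
V=T^{-1/2},\qquad\Lambda=T^{\kappa_1/4},\qquad\eps=T^{-a'},
\]
with $a'$ small, and assume $H\ge\eps^{\kappa_0/2}$. Every term other than $E^\pm$ then saves a power of $T$ over $HL^{h-1}$.

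Split $\Phi^\pm_{\rm hi}$ once more, at frequency $T^{-1/2}$. By Proposition \ref{prop:bilinear}, the lower part also saves a power of $T$. The upper part contributes $O(HZ_T(X))$, where
\[
Z_T(X):=\sum_{\sigma\text{ good}}\ \sum_{b}\ \int_{T^{-1/2}\le|\xi|\le T^{1/2}}\Big|\sum_\beta b(\beta)e(\xi\langle y_\sigma(X),\beta\rangle)\Big|\,d\xi
\]
and $b$ runs over the $\la1$ sequences that can occur as $a_\sigma$ for $X\in\mathcal K$. These sequences and the good tracks depend on $T$, but not otherwise on $L$, $H$, or $X$.

For each $\sigma$ choose $\lambda\in P(\sigma)$ with maximal support and comparable weights. By Proposition \ref{prop:linear}(3), replacing $y_\sigma(X)$ by $d_\lambda(X)$ changes the inner sum by $O(1)$. Let $Z_T'$ denote $Z_T$ after this replacement. The inner sum is periodic in the vector $d_\lambda(X)$, with period $1/|\xi|\le T$. By Theorem \ref{theo:shear} and Parseval's identity, its squared $L^2$ norm over $\mathcal K$ is at most
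\[
C\int_{|z|\le CT}\Big|\sum_\beta b(\beta)e(\xi\langle z,\beta\rangle)\Big|^2dz\le CT^h\sum_\beta|b(\beta)|^2\la L^h .
\]
Hence $\int_{\mathcal K}Z'_T\la T^{h+1/2}L^{h/2}\le CL^{h-1}T^{-3}$, using $h\ge6$. For small $a'$ this integral is $O(L^{h-1}T^{-2})$. Recall that $T$ runs over powers of two. By Markov's inequality and the Borel--Cantelli lemma, almost every $X\in\mathcal K$ satisfies $Z_T(X)=O(L^{h-1}/T)$ for all large $T$.
\end{proof}

\subsection*{Surfaces with clustered lengths.}

\begin{theorem}\label{theo:sharp2}
There is a dense set of $X\in\T_g$ with the following property. For every $\vg$ there are $c>0$ and arbitrarily large $L$ such that at least $cL^{h-1}(\log L)^{-2h}$ elements of $\Mod_g\cdot\vg$ have length within $2/L$ of $L$.
\end{theorem}

\begin{proof}
Fix a base track $\tau_0$. For each large power of two $t$, choose an unzipping that satisfies the bound of Lemma \ref{lem:balanced} with $\eps=t^{-1/2}$. In a cone whose branches have length at least $t^{1/2}$, the points with $\min_bw_b<t^{-h}|w|$ account for a proportion $O(t^{-h/2})$ of the size. By the Borel--Cantelli lemma, there is $\lambda\in P(\tau_0)$ with maximal support such that, for all large $t$, it lies in a cone $P(\sigma_t)$ with branch lengths at least $t^{1/2}$, and its weights there satisfy $\min_bw_b\ge t^{-h}|w|$.

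By Theorem \ref{theo:shear}, the surfaces $X$ for which $d_\lambda(X)$ is rational are dense. Fix one. Then $d_\lambda(X)$ takes values in $D^{-1}\ZZ$ on the integer lattice, for some $D\ge1$. By parts (1) and (3) of Proposition \ref{prop:linear},
\[
|\ell_X(\alpha)-\langle d_\lambda(X),\alpha\rangle|\le Ct^he^{-c\sqrt t}\ell_X(\alpha)\qquad(\alpha\in P(\sigma_t)).
\]
Put $L_t:=e^{c\sqrt t/3}$. For large $t$, every length at most $L_t$ of a multi-curve in $P(\sigma_t)$ is within $1/L_t$ of $D^{-1}\ZZ$.

Apply Proposition \ref{prop:chart} on $\sigma_t$, with $f=1$ and with $\varphi$ a fixed bump function near a point $w_0$ of the cone. Choose $B$ so that $B\langle y_{\sigma_t},w_0\rangle=3L_t/4$; then $B\geq cL_t/t$. We obtain at least $c(L_t/t)^h$ elements of $\Mod_g\cdot\vg$ in $P(\sigma_t)$ with length in $[L_t/2,L_t]$. Only $O(L_t)$ points of $D^{-1}\ZZ$ are available, and $t\asymp(\log L_t)^2$. One of these points is the required $L$.
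\end{proof}

Theorem \ref{theo:sharp} follows, since for large $L$ an interval of width $(\log L)^{-2h-1}$ contains the whole cluster.

\begin{thebibliography}{EMM22}

\bibitem[AES16]{AES16} M.~Aka, M.~Einsiedler, and U.~Shapira, \emph{Integer points on spheres and their orthogonal lattices}, Invent. Math. \textbf{206} (2016), 379--396.

\bibitem[AGY06]{AGY06} A.~Avila, S.~Gou\"ezel, and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES \textbf{104} (2006), 143--211.

\bibitem[AHC22]{AHC22} F.~Arana-Herrera and A.~Calderon, \emph{The shapes of complementary subsurfaces to simple closed hyperbolic multi-geodesics}, arXiv:2208.04339.

\bibitem[AHC23]{AHC23} F.~Arana-Herrera and A.~Calderon, \emph{The distribution of critical graphs of Jenkins--Strebel differentials}, arXiv:2305.01717.

\bibitem[AR12]{AR12} A.~Avila and M.~J. Resende, \emph{Exponential mixing for the Teichm\"uller flow in the space of quadratic differentials}, Comment. Math. Helv. \textbf{87} (2012), 589--638.

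\bibitem[Ara20]{Ara20} F.~Arana-Herrera, \emph{Counting hyperbolic multi-geodesics with respect to the lengths of individual components and asymptotics of Weil--Petersson volumes}, Geom. Topol. \textbf{26} (2022).

\bibitem[Ara24]{Ara24} F.~Arana-Herrera, \emph{Effective mapping class group dynamics III: counting filling closed curves on surfaces}, Camb. J. Math. \textbf{12} (2024), 563--622.

\bibitem[BI86]{BI86} E.~Bombieri and H.~Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa \textbf{13} (1986), 449--472.

\bibitem[BK14]{BK14} J.~Bourgain and A.~Kontorovich, \emph{On Zaremba's conjecture}, Ann. of Math. \textbf{180} (2014), 137--196.

\bibitem[Bon96]{Bon96} F.~Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse \textbf{5} (1996), 233--297.

\bibitem[Bon97]{Bon97} F.~Bonahon, \emph{Geodesic laminations with transverse H\"older distributions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{30} (1997), 205--240.

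\bibitem[EMM22]{EMM22} A.~Eskin, M.~Mirzakhani, and A.~Mohammadi, \emph{Effective counting of simple closed geodesics on hyperbolic surfaces}, J. Eur. Math. Soc. \textbf{24} (2022); arXiv:1905.04435.

\bibitem[ES24]{ES24} V.~Erlandsson and J.~Souto, \emph{On the distribution of the components of multicurves of given type}, arXiv:2403.18544.

\bibitem[GM91]{GM91} F.~Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. \textbf{16} (1991), 209--237.

\bibitem[Liu19]{Liu19} M.~Liu, \emph{Length statistics of random multicurves on closed hyperbolic surfaces}, arXiv:1912.11155.

\bibitem[LS02]{LS02} F.~Luo and R.~Stong, \emph{Lengths of simple loops on surfaces with hyperbolic metrics}, Geom. Topol. \textbf{6} (2002), 495--521.

\bibitem[Mar04]{Mar04} G.~A. Margulis, \emph{On some aspects of the theory of Anosov systems}, Springer, 2004.

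\bibitem[Mas82]{Mas82} H.~Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. \textbf{115} (1982), 169--200.

\bibitem[Mir04]{Mir04} M.~Mirzakhani, \emph{Simple geodesics on hyperbolic surfaces and the volume of the moduli space of curves}, Ph.D. thesis, Harvard University, 2004.

\bibitem[Mir08a]{Mir08a} M.~Mirzakhani, \emph{Ergodic theory of the earthquake flow}, Int. Math. Res. Not. (2008), Art. ID rnm116.

\bibitem[Mir08b]{Mir08b} M.~Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. \textbf{168} (2008), 97--125.

\bibitem[MR95]{MR95} G.~McShane and I.~Rivin, \emph{A norm on homology of surfaces and counting simple geodesics}, Int. Math. Res. Not. (1995), 61--69.

\bibitem[PH92]{PH92} R.~C. Penner and J.~L. Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Studies 125, Princeton University Press, 1992.

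\bibitem[Rat87]{Rat87} M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 267--288.

\bibitem[Ris26]{Ris26} M.~S. Risager, \emph{Counting Markov triples and simple geodesics}, arXiv:2610.36069.

\bibitem[SB01]{SB01} Y.~S\"ozen and F.~Bonahon, \emph{The Weil--Petersson and Thurston symplectic forms}, Duke Math. J. \textbf{108} (2001), 581--597.

\bibitem[SV04]{SV04} J.~Solymosi and V.~Vu, \emph{Distinct distances in high dimensional homogeneous sets}, Contemp. Math. \textbf{342} (2004), 259--268.

\bibitem[Vaa85]{Vaa85} J.~D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. \textbf{12} (1985), 183--216.

\bibitem[Vee82]{Vee82} W.~A. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. \textbf{115} (1982), 201--242.

\end{thebibliography}

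\end{document}
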